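\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The giant collision cluster of the dilute hard-sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Join two spheres of a hard-sphere gas if they have collided before time $t$. Simulations of Gabrielov, Keilis-Borok, Sinai and Zaliapin indicate that this graph acquires a giant component at a critical time. We prove that it does, for the deterministic dynamics at equilibrium in the Boltzmann--Grad limit, in every dimension $d\ge2$. At all times, the finite components are described by a branching process with a continuum of types. The fraction of spheres in the largest component converges to the survival probability of this process, and the second largest component is negligible. The transition is continuous, and it occurs when the spectral radius of an explicit integral operator reaches one, which is strictly before the mean free time. At the critical time, the limiting cluster size has a tail of order $k^{-1/2}$.
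\end{abstract}

\maketitle

\section{Introduction}

Over a time interval $[0,t]$, a gas with short-range forces splits into groups of particles that do not interact with each other. Sinai \cite{Sinai} used these \emph{clusters} to construct the dynamics of infinite systems. For hard spheres, they are the components of the graph that records who has collided with whom. For small $t$ they are small, and expansions in their size give one route to Lanford's derivation of the Boltzmann equation (\cite{Lanford,BGSS22}).

Gabrielov, Keilis-Borok, Sinai and Zaliapin \cite{GKSZ} followed the clusters of an elastic billiard numerically. They reported a phase transition: at a critical time one cluster becomes macroscopic, and at that time the cluster sizes follow a power law with exponent close to $5/2$. Patterson, Simonella and Wagner \cite{PSW16} gave a formal kinetic description and solved it for Maxwell molecules. In \cite{PSW17} they studied a model with random collisions, and compared its critical time with the mean free time. Heydecker and Patterson \cite{HP} proved the transition for random collisions whose rate is bilinear in conserved quantities, a class that does not include the hard-sphere rate.

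For the deterministic dynamics, the closest result is that of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS22}. They identify the limiting law of the clusters, also out of equilibrium, on the short time interval where their expansion converges. Results for long times concern a tagged particle or correlation functions (\cite{BLLS,BGS16,DHM}). We know of no proof that the deterministic gas undergoes the transition. Two things stand in the way. The critical time lies beyond the reach of Lanford's series. Moreover, the usual way of merging large components of a random graph is to add independent edges, whereas here the past determines all future collisions.

In this paper we prove the transition at equilibrium in the Boltzmann--Grad limit. If $L_1(t)\ge L_2(t)$ are the two largest cluster sizes among $N$ spheres, then, in probability,
\[
\frac{L_1(t)}N\to\theta(t),\qquad \frac{L_2(t)}N\to0,\qquad\text{where}\quad \theta(t)>0\iff\rho(T_t)>1\iff t>t_c .
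\]
Here $T_t$ is an explicit integral operator and $\rho$ denotes the spectral radius.

Our description of the limit follows the treatment of graphon Hawkes processes by Baars, Laeven and Mandjes \cite{BLM}. They represent events as a cluster process with a continuum of types, separate stable from unstable behavior by the spectral radius of the offspring operator, and characterize a cluster by a fixed-point equation for its transform. This scheme has its roots in general branching processes and inhomogeneous random graphs (\cite{Harris,BJR}). We apply it with collisions as the events and with pairs (time, velocity) as the types. In contrast to a Hawkes event, a collision has offspring in both directions of time.

The gas and the cluster process are defined in Section~\ref{s:def}. In Section~\ref{s:crit}, Theorem~\ref{t:tc} locates $t_c$ and shows that it is smaller than the mean free time. Theorem~\ref{t:theta} shows that $\theta$ is continuous and gives the critical tail $k^{-1/2}$, which corresponds to the exponent $5/2$ for the number of clusters of size $k$.

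In Section~\ref{s:finite}, Theorem~\ref{t:finite} proves convergence of the cluster size distribution at every time. We reduce this to the probability that the gas avoids a prescribed family of thin tubes. That probability is computed by restarting Lanford's argument from an equilibrium bound, an idea of van Beijeren, Lanford, Lebowitz and Spohn \cite{BLLS}.

The main result is Theorem~\ref{t:giant} in Section~\ref{s:giant}. In place of independent edges, we insert a single sphere, a \emph{cue ball}, which knocks a sphere of one large cluster into a sphere of another and touches nothing else. Two macroscopic clusters would allow many such shots, but a configuration can contain only a few. This count is in the spirit of the pivotal-edge arguments of percolation theory, see \cite{ABS}.

\subsection*{Conventions}
Limits $\eps\to0$ are taken along an arbitrary sequence. Constants $C$ may change from line to line. We write $M$ for the standard Gaussian density on $\R^d$ and $\dd n$ for the surface measure on the unit sphere. A \emph{segment} is a path $r\mapsto y+rw$ in the unit torus $\mathbb T^d$, defined on a closed time interval. Two paths \emph{meet} if they are at the same point at the same time.

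\subsection*{Appendix}
Two appendices contain the proofs of Lemmas~\ref{l:diag}, \ref{l:PF} and \ref{l:flat}.

\section{Definitions of the gas and of the cluster process}\label{s:def}

We first describe the gas, and then the branching process that will be its limit. A sphere of diameter $\eps$ has a state $z=(x,v)\in\mathbb T^d\times\R^d$. Put $m(\dd z)=\dd x\,M(v)\dd v$. A finite configuration is \emph{admissible} if its spheres do not overlap.

\begin{assumption}\label{a:gas}
We have $d\ge2$ and $\mu=\eps^{1-d}$. The initial configuration $\omega=\omega_0$ is a Poisson process of intensity $\mu m$, conditioned to be admissible. The spheres move freely between collisions. When two of them touch along a unit normal $n$, their velocities $v,v_*$ become
\begin{equation}\label{e:scatter}
v'=v-((v-v_*)\cdot n)\,n,\qquad v_*'=v_*+((v-v_*)\cdot n)\,n .
\end{equation}
\end{assumption}

The flow $(\omega_t)_{t\in\R}$ is defined almost everywhere and is stationary, see \cite[Chapter 4]{CIP}. Let $N=|\omega|$, and set
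\[
B(v-v_*,n)=((v-v_*)\cdot n)_+,\qquad \nu(v)=\iint B(v-v_*,n)M(v_*)\,\dd n\,\dd v_*,\qquad\bar\nu=\int\nu M\,\dd v .
\]
The mean free time is $1/\bar\nu$.

\begin{definition}
The \emph{$t$-clusters} are the components of the graph in which two spheres are adjacent if they collide during $[0,t]$. We write $N_k(t)$ for the number of spheres in $t$-clusters of size $k$, and $L_1(t)\ge L_2(t)$ for the two largest sizes.
\end{definition}

The Mecke formula for Poisson processes gives, for $H\ge0$ and with the sum over $k$-tuples $Z$ of distinct spheres,
\begin{equation}\label{e:mecke}
\E\sum_{Z}H(Z,\omega\setminus Z)=\mu^k\int\E\big[H(Z,\omega)\one\{\omega\cup Z\text{ admissible}\}\big]\,m^{k}(\dd Z).
\end{equation}
In particular, the $k$-point intensity is at most $\mu^km^k$, so a given sphere overlaps $\omega$ with probability $O(\mu\eps^d)=O(\eps)$. The cases $k=1,2$ now show that $N/\mu\to1$ in $L^2$. By stationarity and the bound for $k=2$, the times $r$ and states $(x,v)$ at which a sphere enters a collision have intensity at most
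\begin{equation}\label{e:flux}
\mu\,\dd r\,\dd x\,\nu(v)M(v)\,\dd v .
\end{equation}
The same holds for the states in which a sphere leaves a collision.

In the limit process, the individuals are the free flights between collisions.

\begin{definition}[Cluster representation]\label{d:cluster}
Fix a horizon $t>0$. A \emph{flight} is traced either forward or backward in time. Its type $(s,v)\in[0,t]\times\R^d$ consists of the time $s$ left until the boundary of $[0,t]$ in that direction, and of its velocity $v$.
\begin{enumerate}[label=(\roman*)]
\item The first flight is traced forward from time $0$. Its type is $(t,v)$, where $v$ has density $M$.
\item A flight of type $(s,v)$ draws an exponential time $E$ of rate $\nu(v)$. If $E\ge s$, it has no children.
\item Otherwise it ends in a collision. Put $r=s-E$ and draw $(v_*,n)$ from the density $B(v-v_*,n)M(v_*)/\nu(v)$. There are three children. Two have types $(r,v')$ and $(r,v'_*)$ and keep the direction of the parent. The third has type $(t-r,v_*)$ and the opposite direction.
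\end{enumerate}
All draws are independent. Each collision brings in one new particle, so the size $S$ of the cluster is one plus the number of collisions. Put $p_k(t)=\Pp(S=k)$ and $\theta(t)=\Pp(S=\infty)$.
\end{definition}

Deleting the collisions after time $s<t$, with their descendants, leaves the process with horizon $s$. Hence $\theta$ is nondecreasing.

A finite cluster can also be described by its initial data. A \emph{diagram} on $k$ point particles consists of a tree $\tau$ on $\{1,\dots,k\}$, initial velocities $v_1,\dots,v_k$, an initial position $x_1$, and a time $t_e\in(0,t)$ and unit vector $n_e$ for each edge $e=\{i<j\}$. The particles move freely, except that $i$ and $j$ scatter according to \eqref{e:scatter} at time $t_e$, with normal $n_e$. The remaining positions are fixed by requiring that $i$ and $j$ meet at time $t_e$. We give diagrams the measure
\[
\dd\mathcal D=\dd x_1\prod_iM(v_i)\,\dd v_i\prod_eB_e\,\dd t_e\,\dd n_e,\qquad B_e=B\big(v_i(t_e-)-v_j(t_e-),n_e\big).
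\]
The straight pieces of a diagram form a finite family $\gamma$ of segments. For any such family, let $\Lambda(\gamma)$ be the sum over its segments of the duration times $\nu(\text{velocity})$.

\begin{lemma}\label{l:diag}
For every $k\ge1$,
\begin{equation}\label{e:pk}
p_k(t)=\frac1{(k-1)!}\sum_\tau\int e^{-\Lambda(\gamma)}\,\dd\mathcal D .
\end{equation}
In almost every diagram the segments have distinct velocities, and two segments meet only at a collision that is an endpoint of both.
\end{lemma}

\section{Fixed-point equations and the critical time}\label{s:crit}

This section concerns the cluster process only. We first study its offspring operator, and then the equation for its transform.

\subsection{The offspring operator}
Equip the types and the collisions with the finite measures
\[
\dd\pi=\dd s\,\nu(v)M(v)\,\dd v,\qquad \dd\hat\pi=\dd r\,B(v-v_*,n)M(v)M(v_*)\,\dd n\,\dd v\,\dd v_* ,
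\]
and write $(f,g)=\int fg\,\dd\pi$. For a function $u$ of the type, its values at the three children are $u^{(1)}=u(r,v')$, $u^{(2)}=u(r,v'_*)$ and $u^{(3)}=u(t-r,v_*)$. For a function $G$ of the collision, put
\[
\langle G\rangle(s,v)=\int_0^se^{-\nu(v)(s-r)}\iint G\,B(v-v_*,n)M(v_*)\,\dd n\,\dd v_*\,\dd r .
\]
The maps $(v,v_*,n)\mapsto(v_*,v,-n)$ and $(v,v_*,n)\mapsto(v',v'_*,-n)$ preserve $\hat\pi$. So each $u\mapsto u^{(i)}$ is an isometry from $L^p(\pi)$ into $L^p(\hat\pi)$, for $1\le p\le\infty$. By the inequalities of Jensen and Young, $\langle\cdot\rangle$ is a contraction in the other direction. The \emph{offspring operator} is
\[
T_tu=\langle u^{(1)}+u^{(2)}+u^{(3)}\rangle .
\]

We need two known facts about the operators
\[
K_+f(v)=\iint\big(f(v')+f(v'_*)\big)BM(v_*)\,\dd n\,\dd v_*,\qquad K_-f(v)=\iint f(v_*)BM(v_*)\,\dd n\,\dd v_* .
\]
First, $\nu^{-1}K_\pm$ are compact on $L^2(\nu M)$ (\cite{LS}). Second, the linearized Boltzmann operator $\mathsf L=K_+-K_--\nu$ is self-adjoint and nonpositive on $L^2(M)$, with domain $\{f:\nu f\in L^2(M)\}$, and it annihilates $1$ and $|v|^2$ (\cite[Chapter 7]{CIP}). The kernel of $K_-$ is a multiple of $|v-v_*|$, so $K_-$ is Hilbert--Schmidt on $L^2(M)$.

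\begin{lemma}\label{l:PF}
The operator $T_t$ is compact on $L^p(\pi)$ for $1<p<\infty$. Its spectral radius $\rho(t)>0$ does not depend on $p$ and is a simple eigenvalue. The corresponding eigenfunctions $\phi$ of $T_t$ and $\psi$ of $T_t^*$ can be chosen positive a.e., and lie in $L^3(\pi)$. The function $\rho$ is continuous and strictly increasing, with $\rho(0+)=0$.
\end{lemma}

\begin{theorem}\label{t:tc}
There is a unique $t_c>0$ with $\rho(t_c)=1$. With $\kappa=1/(8d)$, it satisfies
\[
\bar\nu\,t_c\le\frac2{1-\kappa+\sqrt{1+6\kappa+\kappa^2}}<1 .
\]
\end{theorem}

The bound is below $0.948$ for $d=2$ and below $0.963$ for $d=3$.

\begin{proof}
We relate the equation $T_tu=u$ to a self-adjoint problem, which we then test on conserved quantities. Let $\mathcal H_t$ consist of the $a\in L^2([0,t];L^2(M))$ with $a(s)=a(t-s)$. On $\mathcal H_t$ define
\[
\Sigma_ta(s)=\int_0^te^{|s-r|\mathsf L}a(r)\,\dd r .
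\]
Since $e^{-\lambda|s|}$ is positive definite for every $\lambda\ge0$, the spectral theorem gives $\Sigma_t\ge0$. The operator $\Sigma_tK_-$ is Hilbert--Schmidt. Hence $K_-\Sigma_tK_-$ is compact, and so are $\Sigma_t^{1/2}K_-$ and the self-adjoint operator $\Sigma_t^{1/2}K_-\Sigma_t^{1/2}$. Let $\beta(t)$ be the top of the spectrum of the latter. If the time intervals are centered at $0$, then $\Sigma_t$ is norm continuous in $t$, because its kernel is bounded. Thus $\beta$ is continuous and $\beta(0+)=0$.

Let $\chi$ be a unit vector of $L^2(M)$ in the span of the orthonormal functions $1$ and $(|v|^2-d)/\sqrt{2d}$. Regarded as constant in time, it satisfies $\Sigma_t\chi=t\chi$. Therefore $\beta(t)\ge t\int\chi\,K_-\chi\,M\,\dd v$. The mean collision rate between centered Gaussians of variances $\vartheta_1$ and $\vartheta_2$ is $\bar\nu\sqrt{(\vartheta_1+\vartheta_2)/2}$. Differentiating at $\vartheta_1=\vartheta_2=1$ shows that the matrix of $K_-$ in our basis is
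\[
\bar\nu\begin{pmatrix}1&\sqrt\kappa\\ \sqrt\kappa&-\kappa\end{pmatrix}.
\]
Its largest eigenvalue is $\lambda_*=\bar\nu(1-\kappa+\sqrt{1+6\kappa+\kappa^2})/2>\bar\nu$. So $\beta(t)=1$ for some $t\le1/\lambda_*$.

For this $t$ there is a nonzero $a\in\mathcal H_t$ with $a=\Sigma_tK_-a$. Put $u(s)=\int_0^se^{(s-r)\mathsf L}K_-a(r)\,\dd r$. Then $u(s)+u(t-s)=a(s)$, so $u\ne0$. By the spectral theorem and Young's inequality, $\mathsf Lu$ is square integrable. Hence $u\in L^2(\pi)$ and
\[
\partial_su=\mathsf Lu+K_-a=-\nu u+K_+u+K_-u(t-\cdot),\qquad u(0)=0 .
\]
Integrating in $s$ gives $u=T_tu$. Thus $\rho(t)\ge1$, and Lemma~\ref{l:PF} completes the proof.
\end{proof}

\subsection{The transform of a cluster}
For $\zeta\in(0,1]$, put $u_\zeta(s,v)=1-\E[\zeta^{X};X<\infty]$, where $X$ is the number of collisions in the process started from one flight of type $(s,v)$. Then $u_\zeta\downarrow u_1$ as $\zeta\uparrow1$, and $u_1$ is the survival probability. Conditioning on the first collision gives the fixed-point equation
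\begin{equation}\label{e:fp}
u_\zeta=\Big\langle1-\zeta\prod_{i=1}^3(1-u_\zeta^{(i)})\Big\rangle=(1-\zeta)\langle1\rangle+\zeta T_tu_\zeta-\zeta\langle\Delta(u_\zeta)\rangle ,
\end{equation}
where $\Delta(u)=\sum_{i<j}u^{(i)}u^{(j)}-u^{(1)}u^{(2)}u^{(3)}$. In the same way,
\begin{equation}\label{e:root}
1-\E[\zeta^{S-1};S<\infty]=\int e^{-\nu(v)(t-r)}\Big(1-\zeta\prod_{i=1}^3(1-u_\zeta^{(i)})\Big)\dd\hat\pi .
\end{equation}

\begin{theorem}\label{t:theta}
We have $\theta(t)>0$ if and only if $t>t_c$. The function $\theta$ is continuous. Moreover, there is $c\in(0,\infty)$ such that $\sum_{l\ge k}p_l(t_c)\sim ck^{-1/2}$ as $k\to\infty$.
\end{theorem}

\begin{proof}
Pairing \eqref{e:fp} with $\psi$ gives, with $\rho=\rho(t)$,
\begin{equation}\label{e:pair}
(1-\zeta\rho)(\psi,u_\zeta)+\zeta(\psi,\langle\Delta(u_\zeta)\rangle)=(1-\zeta)(\psi,\langle1\rangle).
\end{equation}
For $0\le u\le1$ we have $\|\Delta(u)\|_{3/2}\le3\|u\|_3^2$ and $\Delta(u)\ge u^{(1)}u^{(2)}$. If $u\neq0$, then $\int u^{(1)}u^{(2)}\dd\hat\pi=\int u(r,v)u(r,v_*)\,\dd\hat\pi>0$.

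\emph{The threshold.} By \eqref{e:root}, $\theta(t)>0$ exactly when $u_1\ne0$ in $L^3(\pi)$. In that case \eqref{e:pair} with $\zeta=1$ gives $\rho>1$.

Suppose instead that $u_1=0$, so that $\|u_\zeta\|_3\to0$. Put $w_\zeta=u_\zeta/\|u_\zeta\|_3$. Since $u_\zeta\ge(1-\zeta)\langle1\rangle$, equation \eqref{e:fp} gives $w_\zeta\le C+T_tw_\zeta$. As $T_t$ is compact, the functions $w_\zeta^3$ are uniformly integrable. So no subsequence of $w_\zeta$ tends to zero in measure, and $\liminf_{\zeta\uparrow1}(\psi,w_\zeta)>0$. On the other hand, \eqref{e:pair} gives $(\zeta\rho-1)(\psi,w_\zeta)\le3\|\psi\|_3\|u_\zeta\|_3\to0$. Hence $\rho\le1$.

\emph{The critical tail.} Let $t=t_c$. Then $u_1=0$, and \eqref{e:pair} yields
\begin{equation}\label{e:crit}
(\psi,\langle\Delta(u_\zeta)\rangle)\sim(1-\zeta)(\psi,\langle1\rangle).
\end{equation}
In particular $1-\zeta=O(\|u_\zeta\|_3^2)$, so $w_\zeta-T_tw_\zeta\to0$ in $L^{3/2}$ by \eqref{e:fp}. By compactness and uniform integrability, every sequence $\zeta\uparrow1$ has a subsequence along which $w_\zeta$ converges in $L^3$ to a nonnegative fixed point of $T_t$. Thus $w_\zeta\to\phi$, normalized in $L^3$. It follows that $\Delta(u_\zeta)/\|u_\zeta\|_3^2\to\sum_{i<j}\phi^{(i)}\phi^{(j)}$ in $L^{3/2}$. By \eqref{e:crit}, $\|u_\zeta\|_3$ is asymptotic to a positive multiple of $\sqrt{1-\zeta}$. By \eqref{e:root}, so is $1-\E\zeta^{S-1}$. The Tauberian theorem for power series with monotone coefficients \cite[XIII.5]{Feller} gives the tail.

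\emph{Continuity.} If the cluster cut at time $s$ is finite, then almost surely it is unchanged when cut slightly later. So $\theta$ is right-continuous. It remains to prove left-continuity at $t>t_c$.

Let $\tilde u(s,v)$ be the probability that there is an infinite line of descent whose collisions all lie in $[\delta,t-\delta]$, for some $\delta>0$. Then $\tilde u\le u_1<1$, and $\tilde u$ solves \eqref{e:fp} with $\zeta=1$. It is nonzero, because $t-2\delta>t_c$ for small $\delta$. Consider
\[
\tilde Tf=\Big\langle\sum_if^{(i)}\prod_{j\ne i}(1-\tilde u^{(j)})\Big\rangle .
\]
A positive operator on $L^2$ that is dominated by a compact one is compact (\cite{DF}). So, as in the proof of Lemma~\ref{l:PF}, $\tilde T^*$ has an a.e.\ positive eigenfunction $\tilde\psi$, with eigenvalue $\tilde\rho$ say. The fixed-point equations give
\[
\tilde u\ge\tilde T\tilde u+\langle\tilde u^{(1)}\tilde u^{(2)}\rangle,\qquad u_1-\tilde u\le\tilde T(u_1-\tilde u).
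\]
Pairing with $\tilde\psi$, the first inequality shows that $\tilde\rho<1$, and then the second shows that $u_1=\tilde u$ a.e. By conditioning on the first collision as in \eqref{e:root}, an infinite cluster almost surely has an infinite line of descent in some $[\delta,t-\delta]$. Hence $\theta(t)=\theta(t-)$.
\end{proof}

\section{Convergence of the finite clusters}\label{s:finite}

A set of spheres is a cluster if its own evolution is connected and the rest of the gas, evolving by itself, never touches it. We therefore begin with the probability that the gas avoids given paths.

\subsection{Avoiding thin tubes}
For a finite family $\gamma$ of segments in $[0,t]$, let $A(\gamma)$ be the event that no center of a sphere is ever within distance $\eps$ of the simultaneous position of a segment. The segments do not act on the gas. We write $\gamma^\eps\to\gamma$ if the time intervals are fixed and the positions and velocities converge.

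We also need a version that looks at the gas at finitely many times. Take a time grid of mesh at most $h$ that contains all endpoints, and cut the segments at the grid points. For a piece defined on $[r,r']$, its \emph{tube} is the set of states at time $r$ whose free motion comes within $\eps$ of that piece. Let $A_h(\gamma)$ be the event that, for every piece, $\omega_r$ has no point in its tube.

\begin{lemma}\label{l:grid}
Under Assumption~\ref{a:gas}, $\Pp(A(\gamma)\triangle A_h(\gamma))\le Ct(h+\eps)\sum(1+|w|)$, where the sum runs over the velocities $w$ of the segments and $C$ depends only on $d$.
\end{lemma}

\begin{proof}
If the events differ, then during some grid interval a sphere enters or leaves a collision along a straight line that comes within $\eps$ of a segment during that interval. Given the collision time and the velocity $v$ of the sphere, this confines its position to a set of volume at most $C\eps^{d-1}(\eps+h|v-w|)$. Now integrate against \eqref{e:flux}.
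\end{proof}

Let $F$ be a $[0,1]$-valued function of configurations that vanishes on inadmissible ones. For $Z=(z_1,\dots,z_k)$, with $k\ge0$, put
\[
R_F(Z)=\E F(\omega\cup Z)\in[0,1].
\]
By \eqref{e:mecke}, $M^{\otimes k}R_F$ is the rescaled $k$-point correlation function of the measure $F\,\dd\Pp$. The bound $R_F\le1$ is what allows us to reach arbitrary times.

\begin{definition}
Let $\Gamma$ be a finite set of segments, possibly of infinite duration. A tuple $Z$ is \emph{$(s,\Gamma)$-good} if the paths $r\mapsto x_i+(r-s)v_i$, $r\in\R$, meet no segment of $\Gamma$, and do not meet each other for $r\le s$. A family $(F^\eps)$ is \emph{$(s,\Gamma)$-flat with value $c$} if the $R_{F^\eps}$ have $[0,1]$-valued versions such that $R_{F^\eps}(Z^\eps)\to c$ whenever $Z^\eps\to Z$ and $Z$ is $(s,\Gamma)$-good.
\end{definition}

Taking $k=0$, flatness implies $\E F^\eps\to c$. The indicator of admissibility is $(s,\emptyset)$-flat with value $1$, by the remark after \eqref{e:mecke}.

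\begin{lemma}\label{l:flat}
Under Assumption~\ref{a:gas}, let $(F^\eps)$ be $(s,\Gamma)$-flat with value $c$.
\begin{enumerate}[label=(\roman*)]
\item For every $r>0$, the family $\omega\mapsto F^\eps(\omega_{-r})$ is $(s+r,\Gamma)$-flat with value $c$.
\item Let $\gamma^\eps\to\gamma$ be single segments on $[s,s']$, with tubes $D^\eps$. Suppose that $\gamma$ meets $\Gamma$ at no more than countably many times. Then $F^\eps(\omega)\one\{\omega\cap D^\eps=\emptyset\}$ is $(s,\Gamma\cup\{\gamma\})$-flat with value $ce^{-\Lambda(\gamma)}$.
\end{enumerate}
The new versions are given by explicit integrals, and depend measurably on any parameters of $F^\eps$ and $\gamma^\eps$.
\end{lemma}

\begin{proposition}\label{p:void}
Under Assumption~\ref{a:gas}, let $(F^\eps)$ be $(s,\Gamma)$-flat with value $c$, where the segments of $\Gamma$ end by time $s$. Let $\gamma^\eps\to\gamma$ be finite families of segments in $[s,t]$, and suppose that the velocities in $\gamma$ are distinct. Then
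\[
\E\big[F^\eps(\omega_s)\one_{A(\gamma^\eps)}\big]\to ce^{-\Lambda(\gamma)} .
\]
\end{proposition}

\begin{proof}
Fix a grid. Apply Lemma~\ref{l:flat}(ii) once for each piece that starts at a grid point, and Lemma~\ref{l:flat}(i) to move to the next grid point. This shows that $F^\eps(\omega_s)\one_{A_h(\gamma^\eps)}$, as a function of $\omega_t$, is $(t,\Gamma\cup\gamma)$-flat with value $ce^{-\Lambda(\gamma)}$. Its expectation therefore converges to this value. Now let $h\to0$ and use Lemma~\ref{l:grid}.
\end{proof}

\subsection{The cluster size distribution}

\begin{theorem}\label{t:finite}
Under Assumption~\ref{a:gas}, $N_k(t)/N\to p_k(t)$ in probability, for every $t>0$ and $k\ge1$.
\end{theorem}

\begin{proof}
We compute two moments. Call an admissible $k$-tuple $Z$ \emph{connected} if, evolving alone, it forms one $t$-cluster, and let $\gamma_Z$ be the family of its free flights. By \eqref{e:mecke},
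\begin{equation}\label{e:first}
\frac{\E N_k(t)}\mu=\frac{\mu^{k-1}}{(k-1)!}\int_{Z\text{ connected}}\Pp(A(\gamma_Z))\,m^k(\dd Z).
\end{equation}

We use the change of variables of \cite{BGSS22}. Among the collisions of $Z$, keep the $k-1$ that join two groups not connected before. They define a tree $\tau$, times $t_e$ and normals $n_e$. These data, with $x_1$ and the initial velocities, determine $Z$: go through the edges in time order, and translate the two groups into contact. A translation does not change the velocities within a group. So at each step the relative position of the two groups has volume element $\eps^{d-1}B^\eps_e\,\dd t_e\,\dd n_e$, where $B_e^\eps$ is evaluated at the actual incoming velocities. The powers of $\eps$ cancel $\mu^{k-1}$. The new variables range over those values for which no two groups touch before they are joined. By conservation of energy, $B_e^\eps\le(2\sum_i|v_i|^2)^{1/2}$, so dominated convergence applies.

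By Lemma~\ref{l:diag}, for almost every diagram and all small $\eps$, the reconstructed spheres have no collisions other than the prescribed ones. Then $B^\eps_e=B_e$, and $\gamma_Z$ converges to the family $\gamma$ of the diagram. Proposition~\ref{p:void} gives $\Pp(A(\gamma_Z))\to e^{-\Lambda(\gamma)}$. Hence \eqref{e:first} converges to \eqref{e:pk}.

For two distinct clusters $Z,Z'$ we drop the requirement that they avoid each other. The same argument, with $\Pp(A(\gamma_Z\cup\gamma_{Z'}))\to e^{-\Lambda(\gamma)-\Lambda(\gamma')}$, bounds their contribution to $\mu^{-2}\E N_k(t)^2$ by $p_k(t)^2+o(1)$. Pairs of spheres in the same cluster contribute at most $k/\mu$. So $N_k(t)/\mu\to p_k(t)$ in $L^2$, and we recall that $N/\mu\to1$.
\end{proof}

\section{Emergence of the giant cluster}\label{s:giant}

By Theorem~\ref{t:finite}, a fraction $\theta(t)$ of the spheres lies in clusters of diverging size. We now show that almost all of these spheres lie in the same cluster.

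\begin{theorem}\label{t:giant}
Under Assumption~\ref{a:gas}, for every $t>0$,
\[
\frac{L_1(t)}N\to\theta(t)\qquad\text{and}\qquad\frac{L_2(t)}N\to0\qquad\text{in probability.}
\]
In particular, a macroscopic cluster exists if and only if $t>t_c$, and it is unique.
\end{theorem}

We first construct the cue ball and show that typical pairs of spheres admit a shot. Throughout, $0<s<t$ are fixed.

\subsection{The cue ball}
Let $a=(x_a,v_a)$ and $b=(x_b,v_b)$ be states at time $s$. Lift their positions to $[0,1)^d$, and let $x_a(r),x_b(r)$ be their free motions in $\R^d$. A \emph{shot} is a parameter $\alpha=(\tau_1,\tau_2,n,\eta)$ with $s<\tau_1<\tau_2<t$, $|n|=1$ and $\eta\in\R^d$. Shots carry the finite measure $\dd\alpha=\dd\tau_1\dd\tau_2\,\dd n\,M(\eta)\dd\eta$. Put
\[
w=\frac{x_b(\tau_2)-\eps n-x_a(\tau_1)}{\tau_2-\tau_1},\quad \sigma=|w-v_a|,\quad e=\frac{w-v_a}\sigma,\quad g=(w\cdot e)e+\eta-(\eta\cdot e)e .
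\]
The \emph{cue ball} has velocity $g$ and is at $x_a(\tau_1)-\eps e$ at time $\tau_1$. Let $z(\alpha)$ be its state at time $s$. At time $\tau_1$ it hits $a$, which leaves with velocity $v_a+\sigma e=w$. If $(w-v_b)\cdot n>0$, then $a$ hits $b$ at time $\tau_2$. The shot creates five new segments in $[0,t]$: two for the cue ball, two for $a$ and one for $b$. We call this family $\gamma^\eps_\alpha$.

In the variables of the first collision, $m(\dd z)=\eps^{d-1}\sigma\,\dd\tau_1\,\dd e\,M(g)\dd g$. We have $\dd g=\dd\sigma\,\dd g^\perp$, where $g^\perp$ is the component orthogonal to $e$, and
\[
\sigma^{d-1}\dd\sigma\,\dd e=\dd w=\eps^{d-1}(\tau_2-\tau_1)^{-d}B(w-v_b,n)\,\dd\tau_2\,\dd n .
\]
Let $M_1$ be the standard Gaussian density on $\R$. After the unused coordinate $\eta\cdot e$ is integrated out, we obtain the local change of variables
\begin{equation}\label{e:jac}
\mu^2m(\dd z)=j^\eps\,\dd\alpha,\qquad j^\eps=\sigma^{2-d}(\tau_2-\tau_1)^{-d}B(w-v_b,n)M_1(w\cdot e).
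\end{equation}

Now suppose that $\omega_s=\xi\cup\{a,b\}$. Call a sphere \emph{quiet} if it has no collision during $[s,t]$. We use three indicators.
\begin{itemize}
\item $Q=1$ if $a$ and $b$ are quiet.
\item $I^+(\alpha)=1$ if $Q=1$ and two further conditions hold during $[s,t]$. The three spheres of the shot have exactly the two planned collisions with each other, and $\xi$, evolving alone, avoids $\gamma_\alpha^\eps$.
\item $I^-(z)=1$ if the gas avoids, during $[0,s]$, the free path that has state $z$ at time $s$.
\end{itemize}
The shot \emph{succeeds} if $I^+(\alpha)I^-(z(\alpha))=1$. Adding the cue ball to $\omega_s$ then adds the two planned collisions, and leaves all other collisions in $[0,t]$ as they were.

If $I^+(\alpha)=1$, then the forward evolution of $\omega_s\cup\{z(\alpha)\}$ determines $a$, $b$ and $\alpha$, up to the unused coordinate. So \eqref{e:jac} gives, for every $H\ge0$,
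\begin{equation}\label{e:inj}
\sum_{a\ne b\in\omega_s}\int j^\eps I^+(\alpha)H(z(\alpha))\,\dd\alpha\le\mu^2\int H\,\dd m .
\end{equation}
We measure the supply of successful shots by
\[
V(a,b)=\int(j^\eps\wedge1)\,I^+(\alpha)I^-(z(\alpha))\,\dd\alpha,\qquad \bar V(a,b)=\int(j^0\wedge1)\,e^{-\Lambda(\gamma^0_\alpha)}\,\dd\alpha .
\]
The function $\bar V$ is deterministic, does not depend on $\eps$, and is positive almost everywhere.

\begin{lemma}\label{l:shots}
Under Assumption~\ref{a:gas}, $\mu^{-2}\,\E\sum_{a\ne b\in\omega_s}|V(a,b)-Q\bar V(a,b)|\to0$.
\end{lemma}

\begin{proof}
Define $I_h^-$ and $V_h$ by using the event $A_h$ in place of $A$ on $[0,s]$. By \eqref{e:inj} with $H=|I^--I^-_h|$, and by Lemma~\ref{l:grid},
\[
\mu^{-2}\,\E\sum_{a\ne b}|V-V_h|\le C(h+\eps).
\]
So it suffices to treat $V_h$ for fixed $h$. We apply \eqref{e:mecke} at time $s$, which makes $a,b$ deterministic and gives $\xi$ the equilibrium law. Put
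\[
Y(\alpha)=(j^\eps\wedge1)I^+(\alpha)I^-_h(z(\alpha)),\quad y(\alpha)=(j^0\wedge1)e^{-\Lambda(\gamma_\alpha^0)},\quad q=e^{-(t-s)(\nu(v_a)+\nu(v_b))}.
\]
We claim that, for almost every $(a,b,\alpha,\alpha')$,
\begin{equation}\label{e:three}
\E Q\to q,\qquad\E Y(\alpha)\to q\,y(\alpha),\qquad\E[Y(\alpha)Y(\alpha')]\to q\,y(\alpha)y(\alpha').
\end{equation}
Since $QY=Y$, bounded convergence then gives $\int\E(V_h-Q\bar V)^2\,\dd m^2\to0$, which proves the lemma.

We prove the last limit in \eqref{e:three}. The other two follow in the same way, with one shot or none. We may assume that $j^0>0$ for both shots.

At $\eps=0$, a shot and the free motions of $a,b$ before it form a diagram on three particles. The substitutions $x_b\mapsto w\mapsto(\sigma,e)$ show that null sets of diagrams correspond to null sets of $(a,b,\alpha)$. By Lemma~\ref{l:diag}, we may therefore assume that there are no unplanned contacts among the three spheres for small $\eps$, and that $v_a$, $v_b$ and the five new velocities are distinct. For almost every $(a,b)$, the free paths of $a$ and $b$ never meet, and each new velocity has a non-atomic law under $\dd\alpha$. So we may also assume that the new velocities of $\alpha$ and $\alpha'$ differ.

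Let $\Gamma$ consist of the two limiting cue-ball paths on $[0,s]$. Then $(a,b)$ is $(s,\Gamma)$-good. By the proof of Proposition~\ref{p:void}, the function $F^\eps=I_h^-(z(\alpha))I_h^-(z(\alpha'))$ of $\omega_s$ is $(s,\Gamma)$-flat with value $e^{-\Lambda(\Gamma)}$.

Put $G^\eps(\xi)=F^\eps(\xi\cup\{a,b\})$, so that $R_{G^\eps}(Z)=R_{F^\eps}(Z,a,b)$. We need this identity, for almost every $Z$, with the chosen version of $R_{F^\eps}$. By Fubini's theorem it holds for almost every value of $a$, $b$ and the two cue-ball states. By \eqref{e:jac} it then holds for almost every $(a,b,\alpha,\alpha')$ at which both values of $j^\eps$ are positive. Hence $(G^\eps)$ is $(s,\Gamma')$-flat with value $e^{-\Lambda(\Gamma)}$, where $\Gamma'$ is $\Gamma$ together with the free paths of $a$ and $b$ on $(-\infty,s]$.

For small $\eps$, $I^+(\alpha)I^+(\alpha')$ is the indicator that $\xi$ avoids twelve segments during $[s,t]$: the free paths of $a$ and $b$, and the five new segments of each shot. Proposition~\ref{p:void}, applied to $G^\eps$, gives the required limit.
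\end{proof}

\subsection{Counting the shots}

\begin{proof}[Proof of Theorem~\ref{t:giant}]
For every $K$ we have $L_1(t)+L_2(t)\le2K+N-\sum_{k\le K}N_k(t)$. Theorem~\ref{t:finite} therefore gives $(L_1(t)+L_2(t))/\mu\le\theta(t)+o(1)$ in probability. It remains to prove that $L_1(t)/\mu\ge\theta(t)-o(1)$.

Call an $s$-cluster \emph{large} if it has more than $K$ spheres. Let $\mathcal U$ be the set of quiet spheres in large $s$-clusters, and let $\mathcal B$ be the set of ordered pairs of spheres of $\mathcal U$ that lie in different $t$-clusters. We shall show that $\mathcal B$ is small.

Let $H(z,\omega_s)$ be the indicator that $z$ is the cue ball of a successful shot for some pair in $\mathcal B$. By \eqref{e:inj} and \eqref{e:mecke},
\begin{equation}\label{e:count}
\mu^{-2}\,\E\sum_{(a,b)\in\mathcal B}V(a,b)\le\E\int H(z,\omega_s)\,m(\dd z)=\mu^{-1}\,\E\sum_{z\in\omega_s}H(z,\omega_s\setminus\{z\}).
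\end{equation}
Consider a sphere $z$ counted in the last sum, with its pair $(a,b)$. The collision graph on $[0,t]$ is that of the gas without $z$, together with the pendant edge $za$ and the edge $ab$. Since $a$ and $b$ were in different components, $ab$ is a bridge. It joins two large $s$-clusters. It also determines $z$, because $a$ is the endpoint that collides twice during $[s,t]$ and $z$ is its first partner.

Bridges lie on no cycle, so these edges form a forest on the set of large $s$-clusters. There are at most $N/K$ such clusters, and $\E N\le\mu$. Hence \eqref{e:count} is at most $1/K$.

For $\delta>0$, split $\mathcal B$ according to whether $\bar V>\delta$. Lemma~\ref{l:shots} and \eqref{e:mecke} give
\[
\limsup_{\eps\to0}\mu^{-2}\,\E|\mathcal B|\le\frac1{K\delta}+m^2\{\bar V\le\delta\}.
\]
With $\delta=K^{-1/2}$, the right-hand side tends to zero as $K\to\infty$.

Each sphere of $\mathcal U$ shares its $t$-cluster with at most $L_1(t)$ spheres of $\mathcal U$, itself included. Thus $|\mathcal B|\ge|\mathcal U|(|\mathcal U|-L_1(t))$, and so $L_1(t)\ge|\mathcal U|-|\mathcal B|^{1/2}$. By stationarity, the number of spheres that are not quiet has the law of $N-N_1(t-s)$. So Theorem~\ref{t:finite} gives $|\mathcal U|/\mu\ge\theta(s)-1+p_1(t-s)-o(1)$ in probability, for every $K$. Letting $K\to\infty$, we find that
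\[
L_1(t)/\mu\ge\theta(s)-1+p_1(t-s)-o(1)\qquad\text{in probability.}
\]
Finally let $s\uparrow t$. Then $p_1(t-s)=\int e^{-(t-s)\nu}M\,\dd v\to1$, and $\theta(s)\to\theta(t)$ by Theorem~\ref{t:theta}.
\end{proof}

\begin{remark}
Since $L_1$ is nondecreasing and $\theta$ is continuous, $L_1/N\to\theta$ in probability uniformly on bounded time intervals.
\end{remark}

\section{Concluding remarks}

We have shown that the collision graph of the dilute equilibrium gas has a continuous phase transition, with a unique giant component after the critical time. A cluster process with a continuum of types determines the critical time, the size of the giant and the law of the finite clusters.

The following questions are not settled here.
\begin{itemize}
\item The simulations of \cite{GKSZ} were run at positive density. Our theorems concern the low-density limit, and say nothing about the infinite-volume gas at a fixed density.
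\item Equilibrium enters through stationarity and the bound $R_F\le1$. Away from equilibrium, one would need a form of Proposition~\ref{p:void} along the solutions treated in \cite{DHM}.
\item For $t\le t_c$ we prove only that $L_1(t)=o(N)$. The analogy with random graphs suggests the orders $\log N$ before $t_c$ and $N^{2/3}$ in a window around it.
\end{itemize}

\section*{Appendix A: Proofs for Sections~\ref{s:def} and~\ref{s:crit}}

Two elementary facts are used here and in Appendix B.
\begin{enumerate}[label=(N\arabic*)]
\item Fix a point of space-time and a segment. The velocities for which the free path through the point meets the segment at another time form a countable union of smooth curves. Since $d\ge2$, this set is null.
\item Fix $v$, and let $(v_*,n)$ have a density. Then each of $v_*$, $v'$, $v'_*$ and $v'-v'_*$ has a density. It suffices to check this when $v_*-v$ is standard Gaussian and $n$ is independent and uniform. Then $v'-v$ and $v'_*-v$ are the projections of $v_*-v$ on $n$ and on $n^\perp$. Their laws are rotation invariant, and their lengths have densities. Finally, $v'-v'_*$ is a reflection of $v-v_*$.
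\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{l:diag}]
Fix the tree, times and normals of a diagram, and choose one of its segments. Reveal the collisions one at a time, moving outward from that segment. Each new collision is attached to the last or to the first revealed segment of some particle, and brings in a new particle. In the former case, take the incoming velocity of the new particle as a new variable. It is the initial velocity of that particle in the revealed diagram. In the latter case, take its outgoing velocity. The two initial velocities are then obtained by the orthogonal map \eqref{e:scatter}. By induction, $(v_1,\dots,v_k)$ is an orthogonal image of the velocity of the chosen segment and the $k-1$ new variables. So $\prod_iM(v_i)\dd v_i$ has the same form in both sets of variables.

Choose the first segment of particle $1$. The new variables are then the velocities $v_*$ of Definition~\ref{d:cluster}. In that definition, a flight of duration $\ell$ contributes $e^{-\ell\nu(v)}$ to the density of a finite cluster, and a collision contributes $BM(v_*)\,\dd r\,\dd n\,\dd v_*$. The factor $B$ equals $B_e$ after a possible change of the sign of $n$, which does not affect \eqref{e:scatter}. Labeling the other particles in a uniformly random order gives \eqref{e:pk}.

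Now choose an arbitrary segment $f_0$, and let $f$ be another one. Condition on all times, and on the variables revealed before the collision at which $f$ is reached. This fixes the line of $f_0$ and the point from which $f$ is traced, up to a common translation. By (N2) the velocity of $f$ has a density. Almost surely it differs from that of $f_0$, and by (N1), $f$ does not meet the line of $f_0$ except possibly at its starting point. That point is the far end of the preceding segment. So, by induction, it lies on the line of $f_0$ only if the preceding segment is $f_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:PF}]
We have
\[
T_tu(s,\cdot)=\int_0^s\nu e^{-\nu(s-r)}\big[\nu^{-1}K_+u(r,\cdot)+\nu^{-1}K_-u(t-r,\cdot)\big]\dd r .
\]
Approximate $\nu^{-1}K_\pm$ in norm by operators of finite rank whose ranges consist of compactly supported functions. This approximates $T_t$ by Hilbert--Schmidt operators, so $T_t$ is compact on $L^2$. It is also bounded on $L^1$ and $L^\infty$. By Krasnosel'skii's interpolation theorem \cite{Kras}, it is compact on $L^p$ for $1<p<\infty$.

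The term with $K_-$ has a kernel that is positive at $((s,v),(s',v_*))$ whenever $s+s'>t$ and $v\ne v_*$. Its square has an a.e.\ positive kernel, so $T_t$ is irreducible. A compact, positive, irreducible operator on $L^p$ has a positive spectral radius. This is a simple eigenvalue of the operator and of its adjoint, with a.e.\ positive eigenfunctions (\cite{dP}, \cite[Chapter V]{Schaefer}). For $p\ge q$, pairing the right eigenfunction for $L^p$ with the left eigenfunction for $L^q$ shows that the two spectral radii agree. The choices $p=3$ and $q=3/2$ give $\phi,\psi\in L^3$.

For $t'<t$, the operator $T_{t'}$ is, after a shift of time, the compression of $T_t$ to the centered subinterval of length $t'$. Since $T_t$ is compact, these compressions are norm continuous in $t'$ and tend to zero as $t'\to0$. The spectral radius is norm continuous on compact operators, so $\rho$ is continuous and $\rho(0+)=0$. Finally, extend the eigenfunction of $T_{t'}$ by zero, and call it $f$. Then $T_tf\ge\rho(t')f$, with strict inequality to the right of the subinterval. Pairing with $\psi$ gives $\rho(t)>\rho(t')$.
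\end{proof}

\section*{Appendix B: Proof for Section~\ref{s:finite}}

We recall the series solution of the BBGKY hierarchy, see \cite{Lanford}. It is derived for measurable densities in \cite{Simonella}, and appears in the grand canonical setting on the torus in \cite{BGSS23}.

Start from $Z=(z_1,\dots,z_k)$ at time $r$ and run the hard-sphere flow backward. At times $r>t_1>\dots>t_J>0$, add spheres $k+1,\dots,k+J$. Sphere $k+l$ is placed at $x_{i_l}(t_l)+\eps n_l$ with velocity $v_{k+l}$, for some parent $i_l<k+l$. If the pair is outgoing, \eqref{e:scatter} is applied before the backward flow continues. Let $\Psi^\eps$ be the tuple obtained at time $0$. For $0\le F\le1$, $F_r(\omega)=F(\omega_{-r})$ and almost every $Z$,
\begin{equation}\label{e:series}
R_{F_r}(Z)=\sum_{J\ge0}\ \sum_{i_1,\dots,i_J}\int R_F(\Psi^\eps)\prod_{l=1}^J\big(v_{k+l}-v_{i_l}(t_l+)\big)\cdot n_l\;M(v_{k+l})\,\dd t_l\,\dd n_l\,\dd v_{k+l}.
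\end{equation}
Parameters that produce an overlap, or for which the flow is undefined, are omitted. Any version of $R_F$ may be used. We have used $\mu\eps^{d-1}=1$, and conservation of energy to divide by $M^{\otimes k}$.

\begin{proof}[Proof of Lemma~\ref{l:flat}]
(i) Let $W^2$ be the sum of the squares of the velocities in $Z$ and of the $J$ added velocities. By conservation of energy, the sum over $i_l$ of $|v_{k+l}-v_{i_l}(t_l+)|$ is at most
\[
(k+J)(1+|v_{k+l}|)\big(1+W/\sqrt{k+J}\big).
\]
We have $(1+W/\sqrt{k+J})^J\le e^{J+W^2/4}$ and $(k+J)^J/J!\le e^{k+J}$. Since $R_F\le1$, the $J$-th term of \eqref{e:series} is at most $C_Z(C_dr)^J$ in absolute value. Here $C_d$ depends only on $d$, and $C_Z$ is locally bounded in $Z$ and independent of $\eps$. It suffices to treat $r<1/C_d$, since the statement can be iterated. As the new version we take the right-hand side of \eqref{e:series}, truncated to $[0,1]$.

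Shift time so that $s=0$. Let $Z^\eps\to Z$, where $Z$ is $(r,\Gamma)$-good, and consider the construction from $Z$ with $\eps=0$. Each added particle creates one or two new free paths through a point on the path of its parent. By (N1), (N2) and induction, the following holds for almost all parameters. The new paths do not meet $\Gamma$. At times up to $t_l$, they meet neither each other nor the paths of the other particles present, except at the point of creation. Hence $\Psi^0$ is $(0,\Gamma)$-good.

For such parameters and small $\eps$, the construction from $Z^\eps$ has no overlaps and no further collisions. Therefore $\Psi^\eps\to\Psi^0$, and $R_{F^\eps}(\Psi^\eps)\to c$. By dominated convergence, the limit of \eqref{e:series} is the series at $\eps=0$ with $R_F$ replaced by $c$. Each of its terms with $J\ge1$ vanishes, because the integrand is odd in $n_J$. The limit is therefore $c$.

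(ii) Write $D=D^\eps$ and $G=F^\eps\one\{\omega\cap D=\emptyset\}$. Inclusion--exclusion and \eqref{e:mecke} give
\begin{equation}\label{e:ie}
R_G(Z)=\one\{Z\cap D=\emptyset\}\sum_{J\ge0}\frac{(-\mu)^J}{J!}\int_{D^J}R_{F^\eps}(Z,Y)\,m^J(\dd Y).
\end{equation}
Again we truncate this expression to $[0,1]$. Since $\mu m(D)$ is bounded, the series is dominated uniformly in $\eps$. If $Z^\eps\to Z$ and $Z$ is $(s,\Gamma\cup\{\gamma\})$-good, then $Z^\eps\cap D=\emptyset$ for small $\eps$.

The states that are within $\eps$ of the segment at time $s$ have $\mu m$-measure $O(\eps)$. Describe any other state in $D$ by its velocity $v$, and by the time $r\in(s,s')$ and normal $n$ of its first contact. Its position is $\gamma^\eps(r)-\eps n-(r-s)v$. If $w^\eps$ is the velocity of $\gamma^\eps$, the measure $\mu m$ becomes
\[
B(v-w^\eps,n)M(v)\,\dd r\,\dd n\,\dd v ,
\]
restricted to the parameters with no earlier contact. By (N1), almost every parameter has this property for small $\eps$. The limiting measure has total mass $\Lambda(\gamma)$.

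For almost every $r$, the point $\gamma(r)$ is not on a segment of $\Gamma$ at time $r$. So (N1) also shows that, for almost every choice of $J$ such parameters, the limit of $(Z^\eps,Y)$ is $(s,\Gamma)$-good. The $J$-th term of \eqref{e:ie} therefore tends to $c(-\Lambda(\gamma))^J/J!$, and these limits sum to $ce^{-\Lambda(\gamma)}$.
\end{proof}

\end{document}
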